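\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\bbc}{\mathbb C}
\newcommand{\cf}{\mathcal F}
\newcommand{\tf}{\widetilde{\mathcal F}}
\newcommand{\cs}{\mathcal S}
\newcommand{\cd}{\mathcal D}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\ev}{^{\mathrm{ev}}}
\newcommand{\od}{^{\mathrm{odd}}}
\newcommand{\hfr}{HF_{\mathrm{red}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Rational instanton homology and\\the Heegaard Floer correction term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
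We prove that the instanton $h$--invariant of an oriented integral homology
$3$--sphere is one half of its Heegaard Floer correction term, both taken with
rational coefficients. We also show that reduced instanton homology consists
of two copies of reduced Heegaard Floer homology, with $u^2-64$ playing the
part of $U$. Thus Heegaard Floer theory determines the rank of Floer's
instanton homology of every homology sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper compares two homomorphisms from the homology cobordism group to the
integers, both of which constrain definite $4$--manifolds with boundary. One is
Fr\o yshov's instanton invariant $h$ \cite{Fr1}. The other is $d/2$, where $d$
is the correction term of Ozsv\'ath and Szab\'o \cite{OS1}. In \cite{Fr4},
Fr\o yshov extracted a third such homomorphism $q_2$ from mod~$2$ instanton
homology and showed that it does not lie in the span of $h$ and $d$. It has
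long been expected that $h$ and $d/2$ coincide, but this has been verified only
for special families, such as the Brieskorn spheres considered in
\cite{Fr2,Fr4}. We prove it in general by identifying the underlying reduced
Floer groups.

\subsection{Statement of main results}

Throughout, $Y$ is an oriented integral homology $3$--sphere and
$\Si=\Si(2,3,5)$ is the boundary of the negative definite $E_8$--manifold, so
that $h(\Si)=1$ and $d(\Si)=2$. In this introduction all Floer groups, and the
invariant $d$, are taken with rational coefficients.

\begin{thm}[Correction terms]\label{thm:hd}
For every oriented integral homology $3$--sphere $Y$,
\[h(Y)=\tfrac12\,d(Y).\]
\end{thm}

Let $I(Y)$ be Floer's instanton homology. Let $\hat I(Y)$ be the reduced group
of \cite{Fr1}, on which the degree~$4$ operator $u$ is normalized so that
$u^2-64$ is nilpotent. Let $\hfr(Y)$ be the torsion submodule of $HF^-(Y)$. We
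fix mod~$2$ gradings by declaring $I(\Si)$ and the free part of $HF^-$ to be
even.

\begin{thm}[Reduced groups]\label{thm:red}
For every $Y$ there is an isomorphism
\[\hat I(Y)\cong\hfr(Y)\oplus\hfr(Y)\]
\begin{description}
\item[(i)] of $\z/2$--graded vector spaces;
\item[(ii)] of $\q[U]$--modules, where $U$ acts on $\hat I(Y)$ as $u^2-64$.
\end{description}
\end{thm}

The dimensions of $I(Y)$ and $\hat I(Y)$ differ by $2|h(Y)|$. Hence:

\begin{cor}
$\dim I(Y)=2\dim\hfr(Y)+|d(Y)|$. In particular, $\pi_1(Y)$ has an irreducible
representation in $\mathrm{SU}(2)$ unless $\hfr(Y)=0$ and $d(Y)=0$.
\end{cor}

Theorem~\ref{thm:hd} also allows one to replace $h$ by $d$ in the results of
\cite{Fr4}. For example:

\begin{cor}
If $d(Y)\le0<q_2(Y)$ then the integral instanton cohomology $I^5(Y;\z)$ has
$2$--torsion.
\end{cor}

The contrast with characteristic~$2$ is sharp. There, instanton homology yields
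both $q_2$ and the invariant $q_3$, which Daemi, Liu and Miller Eismeier
\cite{DLM} used to bound Dehn surgery numbers.

Earlier general comparisons concern the sutured groups, which Kronheimer and
Mrowka \cite{KM2} conjectured to be isomorphic. Li and Ye \cite{LY2} identified
the graded Euler characteristics. Baldwin, Li and Ye \cite{BLY} bounded sutured
instanton homology by the number of generators in an admissible Heegaard
diagram. Together with Sivek, they have described in lectures a programme for
comparing the theories axiomatically. We need, and prove, equality of
dimensions for sutured manifolds with $H_2=0$. For a homology sphere, however,
this only gives the number of cyclic summands of the reduced group. To reach
$h$ we must also find their lengths.

Our argument rests on Baldwin and Sivek's surgery description \cite{BS1,BS3} of
Honda's bypass triangle, and on Li and Ye's method of drilling highly twisted
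tunnels \cite{LY1}. Section~\ref{sec:genus-one} was suggested by Hedden's
calculation \cite{He} for twisted Whitehead doubles.

\subsection{Outline}

We compare instanton homology with monopole Floer homology, using only formal
properties that the two share. The isomorphism between monopole and Heegaard
Floer homology enters at the end. Section~\ref{sec:prelim} and
Proposition~\ref{prop:link} collect the shared properties that we quote.

In Section~\ref{sec:diagrams} we show that a cube of bypass moves on a
handlebody is determined, up to homotopy equivalence, by the vanishing of Floer
homology for compressible sutures. In Section~\ref{sec:parity} we use this
rigidity to build a cobordism map whose image is exactly the even part of a
sutured Floer group. Section~\ref{sec:genus-one} converts that cobordism into a
knot of genus one in $Y$. In both theories, $(-1)$ surgery on this knot
shortens every odd cyclic summand of the reduced group by one and creates a
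known number of new odd summands of length one. This gives an induction on the
length, carried out in Section~\ref{sec:poincare}. The theorems are deduced in
Section~\ref{sec:proofs}.

\section{Two Floer theories}\label{sec:prelim}

\subsection{Closed manifolds}

Until Section~\ref{sec:proofs}, Floer groups have complex coefficients. Let $Z$
be a closed connected oriented $3$--manifold with a $1$--cycle $w$, usually
omitted from the notation. The symbol $\cf(Z)$ stands for either of the
following.
\begin{itemize}
\item The instanton homology of the $\mathrm{SO}(3)$ bundle with $w_2$ dual to
$w$. Here $Z$ must be a homology sphere, or $w$ must have odd intersection
with an oriented surface.
\item The monopole Floer homology $\widehat{HM}_\bullet(Z;\Ga_w)$, where
$\Ga_w$ is the local system of \cite{KM1,KM2} with parameter $t=\sqrt{-1}$.
\end{itemize}
A cobordism with a relative $2$--cycle induces a map. Up to a non-zero scalar,
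this map depends only on the mod~$2$ class of the cycle. Both theories have
the following properties.

\medskip\noindent{\bf(F1) Gradings.} The group $\cf(Z)$ is $\z/2$--graded, and
a cobordism $W$ from $Z$ to $Z'$ has degree
$\frac12(\chi(W)+\sigma(W)+b_1(Z')-b_1(Z))$.

\medskip\noindent{\bf(F2) Exact triangle.} The three $2$--handle cobordisms of
a surgery triad form an exact triangle. One uses a fixed cycle $w$ in the knot
complement and adds to it the core of the surgery torus in one of the three
manifolds. For a knot in a homology sphere this gives
\[\cdots\to\cf(Y_0)\to\cf(Y)\to\cf(Y_{-1})\to\cf(Y_0)\to\cdots,\]
where $w$ generates $H_1(Y_0)$.

For instantons this is Floer's theorem; see \cite{Sc}. For monopoles see
\cite{KMOS} in characteristic~$2$, and \cite{Fre,LRS,QY} for the signs. The
$2$--cycle meets the exceptional sphere in each twofold composite an odd number
of times. With $t=\sqrt{-1}$, the two spin$^c$ structures that cancel
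modulo~$2$ in \cite{KMOS} therefore receive opposite weights.

\medskip\noindent{\bf(F3) Surfaces} \cite{KM2}. Let $R\subset Z$ be a connected
oriented surface of genus $g\ge1$ with $w\cdot R$ odd. Let $\cf(Z|R)$ be the
summand on which $\mu(R)$, respectively $c_1[R]$, has generalized eigenvalue
$2g-2$. For instantons one also requires the point class to have eigenvalue
$2$. This summand vanishes if $R$ is compressible, and it has dimension one if
$R$ is a fibre of a fibration over the circle. It is naturally isomorphic to
$\cf(Z|{-R})$. If $g=1$ then $\cf(Z)$ consists of two copies of $\cf(Z|R)$ for
instantons, and of one copy for monopoles.

\medskip\noindent{\bf(F4) Excision} \cite{KM2}. Suppose $Z'$ is obtained from
$Z$ by replacing a collar of $R$ with a manifold $N$, and let $\bar N$ be $N$
with its two ends identified. Then
\[\cf(Z'|R)\cong\cf(Z|R)\otimes\cf(\bar N|R),\]
naturally with respect to surgeries inside and outside $N$.

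\medskip
A \emph{Lefschetz handle} is a $2$--handle attached along a non-separating
curve in $R$, with framing $-1$ relative to $R$.

\begin{lemma}\label{lemma:collar}
A Lefschetz handle induces an isomorphism on $\cf(\,\cdot\,|R)$. Any collection
of $2$--handles attached in a collar of $R$ induces a map which is zero or
injective.
\end{lemma}

\begin{proof}
In the first case, $R$ compresses in the third manifold of the triangle. In the
second case, (F4) identifies the map with $x\mapsto x\otimes c$ for some
vector $c$.
\end{proof}

\subsection{Sutured manifolds and bands}

All sutured manifolds are balanced. To form a \emph{closure} $(Z,R)$ of
$(M,\ga)$, one glues a thickened connected auxiliary surface to $M$ along $\ga$
and identifies the two resulting boundary components. One sets
$\cs(M):=\cf(Z|R)$, where $w$ is a circle in the auxiliary part meeting $R$
once. Different closures, including those of genus one, are related by
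excision isomorphisms, which commute with surgeries inside $M$ \cite{KM2}.

A \emph{product handle} is a $1$--handle with feet on $\ga$ whose co-core meets
the new suture twice. If $M'$ is obtained from $M$ by adding product handles,
then every closure of $M'$ is a closure of $M$. Conversely, every closure of
$M$ of sufficiently large genus is a closure of $M'$.

Suppose instead that $M'$ is obtained by attaching a $3$--dimensional
$2$--handle along a curve in $\partial M$ that meets $\ga$ twice. Surgery on
this curve with the surface framing turns a closure of $M$ into a closure of
$M'$ \cite{BS1,BS2}. We call the resulting map $\cs(M)\to\cs(M')$ a
\emph{band map}, since $M$ is the complement in $M'$ of a band with ends on the
suture. Turned around, the cobordism is a $2$--handle attached along the core
of the band, closed up by an arc in the auxiliary surface.

For a compact connected oriented surface $F\subset Y$ with non-empty boundary,
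let $Y_F$ be the complementary sutured manifold. When $F$ is a disc we write
$\cs(Y)$ for $\cs(Y_F)$. A general $F$ is a disc with bands attached, so there
is a composite band map
\[b_F:\cs(Y_F)\to\cs(Y).\]
The cobordism does not depend on the choice of bands, because band slides
become handle slides. The rank of $b_F$ in each parity does not depend on the
closure.

Plumbing a left-handed Hopf band (an unknotted annulus of framing $+1$) onto
$F$ along an arc adds to $Y_F$ a product handle with feet at the ends of the
arc. The corresponding band map comes from a Lefschetz handle, so it is an
isomorphism.

\begin{prop}\label{prop:tunnel}
Suppose $H_2(M)=0$. Fix a properly embedded arc with ends on the suture, and
let $M_n$ be the complement of a band along this arc with $n$ twists. For
$n\gg0$ there is an exact sequence of cobordism maps
\[0\to\cs(M_{n-1})\to\cs(M_n)\to\cs(M)\to0,\]
in which the second map is the band map.
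\end{prop}

\begin{prop}\label{prop:knots}
Let $K\subset Y$ be a knot with a Seifert surface of genus $g\ge1$. Let $A_n$ be
the annulus with core $K$ and framing $n$, and put $\Ga_n:=\cs(Y_{A_n})$ and
$b_n:=b_{A_n}$. The Seifert surface defines a grading
$\Ga_n=\bigoplus_i\Ga_n(i)$, and there are bypass maps
$\psi_\pm:\Ga_n(i)\to\Ga_{n+1}(i\pm\frac12)$. Up to non-zero scalars the
following hold.
\begin{description}
\item[(i)] $b_{n+1}\psi_\pm=b_n$.
\item[(ii)] The maps $\psi_\pm$ commute and give a sequence, exact in the middle,
\[\Ga_n(i)\to\Ga_{n+1}(i+\tfrac12)\oplus\Ga_{n+1}(i-\tfrac12)\to\Ga_{n+2}(i).\]
\item[(iii)] $\Ga_1(i)=0$ for $|i|>g$.
\item[(iv)] $b_{2g+1}$ is injective on $\Ga_{2g+1}(0)$.
\end{description}
\end{prop}

Proposition~\ref{prop:tunnel} is \cite[Lemmas~3.21 and 3.22]{LY1}; see also
\cite[Section~2]{BLY}. For Proposition~\ref{prop:knots} see
\cite{Li,GLW,LY1,LY3}. These sources reverse the orientation of $M$. They treat
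instantons over $\bbc$ and, in part, monopoles in characteristic~$2$, where the
exact triangle was first available. Their proofs use only the composition law,
the adjunction inequality, and (F1)--(F4); compare the axiomatic treatment in
\cite{LY2}. They therefore apply to both of our theories.

We also need the construction of the grading from \cite{KM2,BS3}. Let
$S\subset M$ be a surface of genus $g$ whose boundary is connected and meets
$\ga$ twice. In a suitable closure $(Z,R)$ it extends to a closed surface
$\bar S$ of genus $g+1$. The part of $\cs(M)$ in grading $i$ is where $\bar S$
has eigenvalue $2i$. The part in grading $g$ is $\cf(Z|R')$, where $R'$ is the
oriented sum of $R$ and $\bar S$. Moreover, $(Z,R')$ is a closure of the
manifold obtained by decomposing $M$ along $S$.

\section{Cubes of chain complexes}

Let $L$ be a finite set. A \emph{cube} on $L$ is a cochain complex of vector
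spaces
\[X=\bigoplus_{v\in\{0,1\}^L}X_v\]
whose differential maps $X_v$ into $\bigoplus_{v'\ge v}X_{v'}$. We write
$\Hom(X,X')$ for the complex of linear maps with the same property. Cubes form
a triangulated homotopy category, in which we usually suppress degree shifts.
Every cube is equivalent to one whose vertex complexes $X_v$ have zero
differential. In particular, a cube with acyclic vertices is contractible.

For $s\in L$ there are three cubes on $L\setminus\{s\}$: the quotient
$X|_{s=0}$, the subcomplex $X|_{s=1}$, and the whole complex $X|_{s=2}$. They
form an exact triangle
\[X|_{s=0}\to X|_{s=1}\to X|_{s=2}\to X|_{s=0}.\]
A cube on $L$ is the same thing as the first arrow of this triangle. Replacing
the first arrow by the second is a self-equivalence of the category of cubes.
We may therefore renumber the three values of $s$ cyclically.

A \emph{face} assigns values in $\z/3$ to some elements of $L$; the others are
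\emph{free}. A \emph{state} $t$ is a face with no free elements, and $X_t$ is
the corresponding complex. Directly from the definitions we have an exact
sequence
\begin{equation}\label{eqn:hom}
0\to\Hom(X|_{s=2},X'|_{s=1})\to\Hom(X,X')\to\Hom(X|_{s=0},X'|_{s=0})\to0.
\end{equation}

\begin{prop}[Link surgery]\label{prop:link}
Let $R\subset Z$ have genus at least $2$, and let $L\subset Z\setminus R$ be a
link with a surgery triad, numbered by $\z/3$, on each component. There is a
$2$--periodic cube $X$ on $L$, finite-dimensional in each degree, whose vertices
have homology $\cf(Z_v|R)$ and whose edges induce the $2$--handle maps. Its
restriction to any face is equivalent to the cube of the free components in the
corresponding surgered manifold. In particular, $H(X_t)\cong\cf(Z_t|R)$ for
every state $t$.
\end{prop}

The cycles $w$ vary with the state as in (F2), and they can be prescribed on
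any one face. This is the link surgery theorem \cite{Sc,Bl,QY}, in the form in
which it is proved, namely by filling one component at a time. For monopoles
the complex splits according to $c_1[R]$. For instantons, one cuts down the
parametrized moduli spaces by a divisor for $R$, which lies away from all the
handles. This defines an endomorphism of the cube commuting up to homotopy with
the equivalences, and one takes its generalized eigenspace. See \cite{TY} for a
detailed treatment of this eigenspace decomposition.

\section{Bypass diagrams on handlebodies}\label{sec:diagrams}

\subsection{Sites}

A \emph{diagram} $\cd$ is a sutured handlebody $(H,\ga)$ with a finite set $L$
of disjoint discs in $\partial H$, called \emph{sites}, each meeting $\ga$ in
three parallel arcs. The six endpoints at a site can be joined by three
parallel arcs in three ways, which we call \emph{positions}.

We realize the positions by surgery, as in \cite{BS1,BS3}. At each site, form
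the boundary sum with a solid torus, so that the disc becomes a punctured torus.
Let the suture there consist of three disjoint arcs whose slopes form a triad.
Now do surgery on the core of the solid torus so that one of these slopes bounds
a disc. That disc meets the suture twice. Cutting along it leaves the position
whose middle arc is the arc of the chosen slope.

Thus the cyclic order of the triad orders the three positions, by rotation in
the same sense at every site. We number them by $\z/3$ accordingly. A state $t$
determines a suture $\ga_t$, and the surgered manifold is $(H,\ga_t)$ with
product handles attached. The $2$--handle map from one position to the next is
a band map, since it is attached along a curve of the next slope.

A state is \emph{null} if some curve in $\partial H\setminus\ga_t$ bounds a disc
in $H$ but not in $\partial H\setminus\ga_t$. This happens in the two situations
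that we will meet:
\begin{itemize}
\item $\ga_t$ is disconnected and has a component bounding a disc in $\partial H$;
\item $\ga_t$ misses a non-separating meridian.
\end{itemize}
A face is null if all its states are null. A \emph{product state} is one for
which $(H,\ga_t)$ is a product sutured manifold. A cube on $L$ is \emph{tight} if
$X_t$ is acyclic for every null state $t$. A \emph{Floer cube} of $\cd$ is a cube
given by Proposition~\ref{prop:link}, for either theory, any closure, and any
$w$ with $w\cdot R$ odd.

\begin{lemma}\label{lemma:floer-tight}
A Floer cube is tight, and at each product state its homology is a single copy
of $\bbc$ in one parity. Up to an overall shift, these parities depend only on
the diagram.
\end{lemma}

\begin{proof}
The first two assertions follow from (F3). The degrees of the edge maps are
given by (F1). Any two fibred triples $(Z,R,w)$ of the same genus are connected
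by a chain of Lefschetz handles; to change $w$, pass through a mapping torus with
$H_1=\z$. Hence (F1) also determines the relative parities of the generators,
independently of $w$ and of the theory. Finally, a change of closure is
effected by excision cobordisms away from the link. These are isomorphisms at
every state, and degrees add under composition.
\end{proof}

We say that restriction to faces $F_1,\dots,F_k$ is \emph{fully faithful} if
\[\Hom(X,X')\to\bigoplus_i\Hom(X|_{F_i},X'|_{F_i})\]
is a quasi-isomorphism for all tight cubes $X,X'$.

\subsection{Diagrams on the ball}

The following lemma is a discrete version of the Poincar\'e--Hopf theorem.

\begin{lemma}\label{lemma:ball}
Suppose $H$ is cut into a ball by discs that miss the sites and meet $\ga$ twice
each. Then every state is null or a product, and restriction to any product
state $r$ is fully faithful.
\end{lemma}

\begin{proof}
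Cut along the discs to obtain a diagram on $S^2$. A state is a product if its
suture on $S^2$ is connected, and null otherwise. Renumber so that $r=0$. By
\eqref{eqn:hom}, the kernel of the restriction map is filtered with quotients
\[\Hom(X_{-1_S},X'_{1_S}),\qquad\emptyset\neq S\subset L,\]
where $1_S$ is the indicator function of $S$. It suffices to show that one of
the states $\pm1_S$ is null.

Fix the sites outside $S$ in position $0$ and collapse those in $S$ to points.
We obtain a connected $6$--valent graph on $S^2$ with $n=|S|$ vertices, $3n$
edges and $2n+2$ regions. In each position, the two outer arcs of a site span
two opposite corners. Label every corner with the position in which it is
spanned. The labels then read $0,1,2,0,1,2$ around each vertex, always in the
same sense.

Traverse the boundary of each region, keeping the region on the left. To each
side of each edge assign the number in $\{0,1,2\}$ by which the label increases
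modulo~$3$ along that side. The two numbers on an edge add up to $\pm2$
modulo~$3$, with the same sign for all edges. After reversing the direction of
travel if necessary, they add up to exactly $2$. So the sum of all the numbers
is $6n$. The sum around each region is a multiple of $3$, and $6n<3(2n+2)$.
Hence some region has sum zero, which means that all its corners have the same
label $i$.

In the state $i\cdot1_S$, the boundary of this region is a component of the
suture containing no middle arc. That state is therefore null. Since $r$ is not
null, $i=\pm1$.
\end{proof}

\subsection{Reducing the number of strands}

Consider a rectangle crossed by horizontal strands of the suture, numbered from
the bottom. A site $s_i$ on the strands $i,i+1,i+2$ has the following positions.
\begin{itemize}
\item $I$: the three strands are horizontal.
\item $A_i$: the left ends $i,i+1$ are joined, the right ends $i+1,i+2$ are
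joined, and the left end $i+2$ is joined to the right end $i$.
\item $B_i$: the left ends $i+1,i+2$ are joined, the right ends $i,i+1$ are
joined, and the left end $i$ is joined to the right end $i+2$.
\end{itemize}
Exchanging left and right exchanges $A$ and $B$. We make the choice for which
the cyclic order is $I\to A\to B\to I$. Words describe sites placed from left to
right. A \emph{through strand} is an arc joining the left side of the rectangle
to the right side. For $n\ge2$ consider, on $2n$ strands, the word
\[W_n:=s_{2n-3}\cdots s_3\,s_1\,s_2\,s_4\cdots s_{2n-2}.\]

\begin{lemma}\label{lemma:stairs}
Suppose a diagram contains $W_n$. Suppose also that a vertical arc across the
rectangle is completed to a non-separating meridian by an arc missing the suture
and all sites. Let $F_1$ be the face $s_1=B$. Let $F_2$ be the face where $s_i=I$
for all odd $i$ and $s_i=B$ for all even $i$. Then restriction to $F_1,F_2$ is
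fully faithful.
\end{lemma}

\begin{proof}
Number the positions $B,I,A$ by $0,1,2$. Define faces $\sigma_i,\tau_i$ that fix
$s_1,\dots,s_i$ as follows. The even sites among these are $B$ in both faces. The
odd ones are $A$ in $\sigma_i$ and $I$ in $\tau_i$. Set
\[E_i:=\Hom(X|_{\sigma_i},X'|_{\tau_i}).\]
By \eqref{eqn:hom}, $E_1$ is the kernel of the surjective restriction to $F_1$. We
must show that $E_1\to\Hom(X|_{F_2},X'|_{F_2})$ is a quasi-isomorphism.

Let $i$ be even. If the right ends $j,j+1$ of a word are joined, then multiplying
it on the right by $B_j$ does not change it. Therefore
\[A_{i-1}\cdots A_3A_1B_2B_4\cdots B_{i-2}=A_{i-1}\cdots A_3A_1,\]
and here the right ends $i,i+1$ are joined. Setting $s_i=A$ in $\sigma_{i-1}$
thus creates a closed loop, giving a null face. By \eqref{eqn:hom}, the
restriction $E_{i-1}\to E_i$ has acyclic kernel.

Let $i\ge3$ be odd. In $B_2B_4\cdots B_{i-1}$ the left ends $i,i+1$ are joined, so
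setting $s_i=B$ in $\tau_{i-1}$ gives a null face. By \eqref{eqn:hom}, the
inclusion $E_i\to E_{i-1}$ has acyclic cokernel.

These quasi-isomorphisms commute with the maps to $\Hom(X|_{F_2},X'|_{F_2})$.
Since $F_2=\tau_{2n-2}$, it remains to show that the inclusion
$X|_{\tau_{2n-2}}\to X|_{\sigma_{2n-2}}$ is an equivalence. Put
$P:=B_2B_4\cdots B_{2n-2}$, and change the odd sites from $I$ to $A$ in increasing
order. The successive quotients are the restrictions of $X$ to the faces
\[B_{2j+1}A_{2j-1}\cdots A_3A_1P,\qquad0\le j\le n-2.\]
By induction on $j$, the word $A_{2j-1}\cdots A_1P$ has exactly two through
strands, starting at the left ends $2j+1$ and $2j+2$. These are joined by
$B_{2j+1}$. No through strand remains, so a meridian misses the suture and the
face is null.
\end{proof}

\begin{prop}[Rigidity]\label{prop:rigid}
Every diagram $\cd$ is a face of a diagram $\cd^+$, obtained by adding sites,
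such that the following hold for tight cubes $X,X'$ on $\cd^+$ over any field.
\begin{description}
\item[(i)] If $H(X_t)\cong H(X'_t)$ as graded vector spaces for all product states
$t$, then $X|_\cd$ and $X'|_\cd$ are equivalent.
\item[(ii)] If a chain map $\phi:X\to X'$ of cubes, of any degree, is zero on
$H(X_t)$ for all product states $t$, then $\phi|_\cd$ is null-homotopic.
\end{description}
\end{prop}

\begin{proof}
Choose a complete system of meridians missing the sites. If one of them misses
$\ga$ then all states are null and there is nothing to prove. Along each meridian
that meets $\ga$ in $2n\ge4$ points, insert $W_n$. Between its sites $s_1$ and
$s_2$ insert $W_{n-1}$ on the strands $3,\dots,2n$, and continue in this way down
to $W_2$. This defines $\cd^+$, and $\cd$ is the face where all new sites are in
position $I$.

Call a face \emph{good} if the desired conclusion holds on it. A face of a good
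face is good. If restriction from a face to some of its faces is fully faithful
and the latter are good, then the former is good. For (ii) this is clear. For
(i), lift the given equivalences and their inverses.

Starting from $\cd$, let the sites of $W_n$ on one meridian be free, and apply
Lemma~\ref{lemma:stairs}. In the face $F_2$, the meridian can be moved to meet the
suture twice. In the face $F_1$, it can be routed through the fixed site $s_1$,
from the bottom of the rectangle to the gap between strands $2$ and $3$ on the
right, without meeting the suture. It then crosses the strands $3,\dots,2n$ at the
place where $W_{n-1}$ was inserted. So we may free $W_{n-1}$ and repeat.

Treating the meridians in turn, we reduce to faces in which each meridian misses
the free sites and meets the suture twice. These faces are good by
Lemma~\ref{lemma:ball}.
\end{proof}

\subsection{Comparison of sutured groups}

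\begin{cor}\label{cor:unique}
All Floer cubes of a given diagram that are defined by closures of sufficiently
large genus are equivalent up to a shift.
\end{cor}

\begin{proof}
They extend to Floer cubes of $\cd^+$. Apply Lemma~\ref{lemma:floer-tight} and
Proposition~\ref{prop:rigid}\,(i).
\end{proof}

To compare gradings in the two theories, we shift them, for each genus, so that
$\cf(R\times S^1|R)$ is even. As in Lemma~\ref{lemma:floer-tight}, a change of
closure then alters the gradings of both theories by the same amount.

\begin{prop}\label{prop:dim}
If $M$ is connected and $H_2(M)=0$, then $\cs(M)$ has the same dimension, in each
parity, in the two theories.
\end{prop}

\begin{proof}
For handlebodies this is Corollary~\ref{cor:unique}, applied to a diagram without
sites. With our normalization no shift occurs. In general $\partial M$ is
connected, and $M$ becomes a handlebody after finitely many arcs have been
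drilled out. Drilling preserves the condition $H_2=0$. Now use
Proposition~\ref{prop:tunnel}, (F1), and induction on the number of arcs.
\end{proof}

For instantons, $\cs(Y)$ is framed instanton homology. It has Euler characteristic
one, and $\dim\cs(\Si)=1$ \cite{Sc}. So in both theories the two graded parts of
$\cs(Y)$ differ in dimension by one. We call the larger part $\cs(Y)\ev$.

\section{Selecting one parity}\label{sec:parity}

The goal of this section is to prove the following.

\begin{prop}\label{prop:select}
Let $H$ be a sutured handlebody, and fix a parity. There exist a sutured manifold
$H'$, obtained from $H$ by adding product handles, and a composite of band maps
\[\cs(H'')\to\cs(H')=\cs(H)\]
whose image, in both theories, is the part of $\cs(H)$ of the given parity.
\end{prop}

We first find such a map algebraically, then encode it in a graph, and finally
realize the graph by adding handles to $H$.

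\subsection{A finite test cube}

Apply Proposition~\ref{prop:rigid} to the diagram on $H$ without sites. Call the
enlarged diagram $\cd$ and its set of sites $L$. Number the positions $A,B,I$ by
$0,1,2$, and let $X$ be the Floer cube of $\cd$ given by
Corollary~\ref{cor:unique}. Its total homology $H(X)$ is $\cs(H)$. Shift $X$ so
that the chosen parity is even, and regard it as a cube over $\q$.

\begin{lemma}\label{lemma:test}
There exist a finite-dimensional rational cube $N$ on $L$ and a cycle $x\in N$
such that the evaluation map
\begin{equation}\label{eqn:eval}
\Hom(N,X)\to X,\quad\phi\mapsto\phi(x)
\end{equation}
has image $H\ev(X)$ in homology.
\end{lemma}

\begin{proof}
An endomorphism of $X$ of odd degree is zero on the homology of each product
state, since that homology lies in one parity. By
Proposition~\ref{prop:rigid}\,(ii) it is zero on $H(X)$.

Let $x\in X$ be a cycle of degree $0$. The cube $X$ is the directed union of its
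finite-dimensional rational subcubes $N$ containing $x$. Thus $\Hom(X,X)$ is the
inverse limit of the complexes $\Hom(N,X)$, which are finite-dimensional over
$\bbc$ in each degree. Such limits commute with homology, and images stabilize.
So for large $N$ the image of \eqref{eqn:eval} in homology equals that of
$\Hom(X,X)$. It contains $[x]$ and has no odd part.

Now take the direct sum of such cubes $N$, and the sum of the cycles $x$, over a
basis of $H^0(X)$.
\end{proof}

\subsection{Graphs}

Let $Q$ be a finite set and $G$ a graph with vertex set $Q\sqcup L$. Consider the
cube
\[(\q\overset1\to\q)^{\otimes Q}\otimes X\]
on $Q\sqcup L$. Let $X^G$ be the subcomplex formed by those vertices $v$ of the
cube that do not vanish at both ends of any edge of $G$. Suppose that $G$ has no
edges within $L$, and that $\sigma$ is a maximal independent subset of $Q$ with no
edges to $L$. Projection onto the vertices whose zero set in $Q$ is $\sigma$ is
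then a chain map
\begin{equation}\label{eqn:proj}
X^G\to X.
\end{equation}

\begin{lemma}\label{lemma:graph}
One can choose $G$ and $\sigma$, with no element of $\sigma$ isolated, so that
\eqref{eqn:eval} and \eqref{eqn:proj} have the same image in homology.
\end{lemma}

\begin{proof}
Let $C$ be the complex dual to $N$, regarded as a chain complex. It has a basis
labelled by $\{0,1\}^L$, and the elements with label $\le v$ span a subcomplex
$C_{\le v}$. We have
\[\Hom(N,X)=\bigoplus_vC_{\le v}\otimes X_v,\]
and $x$ is a cocycle on $C$. We may replace $(C,x)$ by any pair related to it by a
map that is a quasi-isomorphism on every $C_{\le v}$.

Add two generators $e,e'$ of label $0$, with $\partial e=e'$ and $x(e)=1$. Replace
every other basis element $c$ by $c-x(c)e$. Then $x$ is the coordinate dual to
$e$, and $e$ occurs in no boundary. Shift degrees so that $C$ lies in degrees
$m,\dots,2m-3$ for some large $m$.

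We realize $C$ as the reduced rational cellular chain complex of a finite complex
$\Delta$. Start with a base point of label $0$ and attach one cell for each basis
element $c$, in order of increasing degree. Let $v$ be the label of $c$. The cells
of lower dimension with label $\le v$ form an $(m-1)$--connected complex, whose
rational Hurewicz map is onto in our range of degrees. After rescaling $c$, we can
therefore attach its cell to this complex with boundary $\partial c$. Using mapping
cones of simplicial maps we keep $\Delta$ simplicial, and we give each simplex the
label of its cell. The cells $e'$ and $e$ can be taken to be the boundary and the
interior of a single maximal simplex. Attach also an extra edge of label $0$ at
the base point.

Let $Q$ be the set of simplices of $\Delta$. Join two elements of $Q$ by an edge
if neither is a face of the other. Join $a\in Q$ to $s\in L$ if the label of $a$
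is non-zero at $s$. The independent subsets of $Q$ are the simplices of the
barycentric subdivision, and $(\q\to\q)^{\otimes Q}$ is the augmented chain complex
of the full simplex on $Q$. Hence
\[X^G=\bigoplus_vC'_{\le v}\otimes X_v,\]
where $C'$ is the augmented chain complex of the subdivision. Take $\sigma$ to be a
top-dimensional simplex in the subdivision of $e$. Its dual cochain pulls back to
$\pm x$ under the subdivision map.
\end{proof}

\subsection{Tubes}

Consider an annulus with six strands, whose core is a non-separating meridian,
carrying the word
\[l'\;l\;(s_1s_4)\;r\;r'.\]
Here $l$ and $r'$ are sites on the strands $2,3,4$, while $l'$ and $r$ are sites
on the strands $3,4,5$. We call this a \emph{tube}. Unless we say otherwise, $l'$
and $r'$ are in position $I$.

When $s_1=s_4=A$, only two strands cross the middle of the annulus. Cutting there
and capping off leaves two discs, which are just neighbourhoods of the sites $l$
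and $r$. We can read this backwards. Given two sites $l,r$ of a diagram, each with
a chosen position, we can add a product handle and four sites so as to form a
tube in which the chosen positions become $I$.

Let $X$ be a tight cube on a diagram containing a tube. Write $X_{AB}$, and so on,
for its restriction to the indicated positions of $s_1,s_4$, with $l=r=I$. Write
$X'_{AB}$, and so on, for the same restriction with $l=r=A$. Let $\nu$ denote the
natural map from an unprimed cube to the primed one.

\begin{lemma}\label{lemma:tube}
The natural map $X_{II}\to X_{AA}$, and the map to $X_{AA}$ from the homotopy fibre
of $\nu:X_{AA}\to X'_{AA}$, factor through each other.
\end{lemma}

\begin{proof}
Number the positions $A,B,I$ of $s_1$ and $s_4$ by $0,1,2$. There is an exact
triangle
\[K\to X_{II}\to X_{AA}\overset\partial\to K,\]
where $K$ contains $X_{BB}$ with quotient $X_{AB}\oplus X_{BA}$. There is also a
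primed version. Inspection of the words gives three facts.
\begin{itemize}
\item $A_2A_3$ contains a loop. So $X'_{II}\simeq0$ and $\partial'$ is an
equivalence.
\item $A_2A_1B_4$ and $B_1A_4A_3$ have no through strands. So
$X'_{AB}\simeq X'_{BA}\simeq0$ and $K'\simeq X'_{BB}$.
\item $B_2B_1$ and $B_4B_3$ contain loops. So $\nu:X_{BB}\to X'_{BB}$ is an
equivalence.
\end{itemize}
It follows that $K\to K'\oplus X_{AB}\oplus X_{BA}$ is an equivalence. The first
component of $\partial$ in this splitting is $\partial'\nu$. It remains to show that
the other two components vanish.

Move $l'$ from $I$ to $A$. On $X_{AB}$ this is an equivalence, because $B_3A_1B_4$
has no through strands. It sends $X_{AA}$ to a contractible cube, because $A_3A_4$
contains a loop. Hence $X_{AA}\to X_{AB}$ is null-homotopic. For $X_{BA}$, move $r'$
instead: $B_1A_4B_2$ has no through strands, and $A_1A_2$ contains a loop.
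\end{proof}

\subsection{Proof of Proposition~\ref{prop:select}}

Choose $G$ and $\sigma$ as in Lemma~\ref{lemma:graph}. We enlarge $\cd$ in three
steps.

First, for each $a\in Q$ take a site on three strands, close the strands up into
three concentric circles, and splice the outer circle into the suture. In position
$0$ or $1$ the result is isotopic to an arc. In position $2$ it contains a loop.

Second, replace each site in $Q\sqcup L$ by a row of copies on the same three
strands. We use one copy for each edge of $G$ at that vertex, and one extra copy.

Third, for each edge of $G$ join the two corresponding copies by a tube. If the
edge joins $a\in\sigma$ to $a'\in Q$, choose the positions $0$ at $a$ and $1$ at
$a'$. For all other edges choose the positions $2,2$. Put the extra copies in
position $2$.

Let $\hat X$ be a Floer cube of the enlarged diagram, for either theory and a
closure of large genus. Restrict it to the face where $s_1=s_4=A$ in every tube.
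Two adjacent copies in positions $A,B$ or $B,A$ create a loop. So this restriction
is equivalent to a cube supported on the vertices at which all copies of each site
agree. That is a cube on $Q\sqcup L$, namely the face where all but the extra
copies are in position $2$. The faces $a=2$ are null for $a\in Q$. By
Corollary~\ref{cor:unique}, this cube is therefore equivalent to
$(\q\to\q)^{\otimes Q}\otimes X$.

Now consider the square formed by the sites $l,r$ of one tube. For both choices of
positions, $(2,2)$ and $(0,1)$, the homotopy fibre of $\nu$ is the subcomplex that
omits the vertex $(0,0)$. Its map to the chosen state is the inclusion in the first
case and the projection in the second. Forming these fibres for all the tubes gives
$X^G$ and the map \eqref{eqn:proj}. Here we use that every element of $Q$ lies on an
edge between $\sigma$ and $Q\setminus\sigma$.

Apply Lemma~\ref{lemma:tube} to one tube at a time. It shows that \eqref{eqn:proj}
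has the same image in homology as the map that moves all the sites $s_1,s_4$ from
$I$ to $A$, the other sites being in their chosen positions. By
Proposition~\ref{prop:link}, the latter is a composite of band maps. Its target is
$H$ with product handles attached, because the copies of each $a\in Q$ form a
non-empty power of $A$ or of $B$. Lemmas~\ref{lemma:test} and \ref{lemma:graph}
complete the proof.\qed

\section{Knots of genus one}\label{sec:genus-one}

Call a surface $F\subset Y$ \emph{selective} if the image of $b_F$ is $\cs(Y)\ev$
in both theories. Plumbing on a left-handed Hopf band preserves this property.

\begin{thm}\label{thm:genus-one}
Every homology sphere $Y$ contains a knot with a selective Seifert surface of genus
one.
\end{thm}

\begin{lemma}\label{lemma:some-genus}
Some knot in $Y$ has a selective Seifert surface of positive genus.
\end{lemma}

\begin{proof}
Choose arcs in the complement of a ball in $Y$ whose exterior is a handlebody. By
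Proposition~\ref{prop:tunnel}, adding sufficiently twisted bands along them, one
after another, gives a surface $F_0$ such that $H=Y_{F_0}$ is a handlebody and
$b_{F_0}$ is onto in both theories. Apply Proposition~\ref{prop:select} to the
parity that $b_{F_0}$ maps to $\cs(Y)\ev$. Realize the product handles of $H'$ by
plumbing left-handed Hopf bands onto $F_0$. Then $H''$ is the complement of a
surface obtained by adding further bands, and this surface is selective. Plumb on
more left-handed Hopf bands to make the boundary connected and the genus positive.
\end{proof}

Let $F$ be such a surface, of genus $g$ and with boundary $K$. We use the notation
of Proposition~\ref{prop:knots}.

\begin{lemma}\label{lemma:extreme}
The map $b_1$ takes each of $\Ga_1(g)$ and $\Ga_1(-g)$ onto $\cs(Y)\ev$.
\end{lemma}

\begin{proof}
Let $\alpha\subset F$ be an arc cutting off a small half-disc, and let $F'$ be the
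rest of $F$. Plumb a left-handed Hopf band along $\alpha$ to obtain a selective
surface $F^+$. One boundary component of $F^+$ is isotopic to $K$, and its collar is
the annulus $A_1$. The surface $F^+$ is obtained from this collar by adding $2g$
bands, whose co-cores are arcs in $F$ with ends on the half-disc. Hence
\[b_{F^+}=b_1\beta,\qquad\beta:\cs(Y_{F^+})\to\Ga_1,\]
where $\beta$ is defined by surgery on the meridians of these bands.

The Hopf band gives a product disc $\delta$ in $Y_{F^+}$ whose boundary runs over
$\alpha$ in $R_+$. Decomposing along $\delta$ yields $Y_F$. Remove from $\delta$ a
thin strip along $\alpha$, and attach in its place a copy of $F'\subset R_+$ pushed
into $Y_{F^+}$. The rest of the boundary of this copy is left on $R_+$. The result
is a surface $S$ of genus $g$ whose boundary meets the suture twice; we orient it
parallel to $R_+$. The meridians of the $2g$ bands pass underneath $S$ without
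meeting it, and in $Y_{A_1}$ the surface $S$ is a Seifert surface for $K$. So
$\beta$ preserves the grading defined by $S$.

Decomposing $Y_{F^+}$ along $S$ gives $Y_F$ together with the product piece
$F'\times I$ lying under $S$, joined along the product disc $\alpha\times I$. The
Floer homology of this manifold has the same dimension as
$\cs(Y_F)\cong\cs(Y_{F^+})$. Thus all of $\cs(Y_{F^+})$ lies in the top grading,
which is $\cf(Z|R')$ in the notation of Section~\ref{sec:prelim}.

In the decomposed manifold, the meridians lie in the union of $R_-$, the half-disc,
and $F'\times I$. This union is contained in a collar of $R_-$. By
Lemma~\ref{lemma:collar}, applied to $R'$, the map $\beta$ is zero or injective. It
is not zero, since $b_{F^+}\neq0$. The top grading of $\Ga_1$ is also isomorphic to
$\cs(Y_F)$, so $\beta$ maps onto it. This proves the assertion for one extreme
grading.

By (F3) the surface $-F$ is selective as well. The same argument applied to $-F$
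gives the other extreme grading.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus-one}]
We show that the annulus $A_{1-2g}$ is selective. On $\Ga_{1-2g}(i)$, the map
$b_{1-2g}$ factors through both $\Ga_1(i+g)$ and $\Ga_1(i-g)$. It therefore vanishes
unless $i=0$, and by Lemma~\ref{lemma:extreme} its image is contained in
$\cs(Y)\ev$.

Conversely, let $z\in\cs(Y)\ev$ and choose $y_\pm\in\Ga_1(\pm g)$ with $b_1y_\pm=z$.
By Proposition~\ref{prop:knots}\,(i) and (iv), the images of $y_+$ and $y_-$ in
$\Ga_{2g+1}(0)$ agree after rescaling. The maps $\psi_\pm$ form a $2g\times2g$ array
of squares with corners
\[\Ga_{1-2g}(0),\quad\Ga_1(g),\quad\Ga_1(-g),\quad\Ga_{2g+1}(0).\]
Using Proposition~\ref{prop:knots}\,(ii) in one square after another, we find
$y\in\Ga_{1-2g}(0)$ mapping to $y_+$. Then $b_{1-2g}y$ equals $z$ up to a non-zero
scalar.

Finally, plumb a left-handed Hopf band onto $A_{1-2g}$ along a spanning arc. The
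result is a selective surface of genus one with connected boundary.
\end{proof}

\section{Sums with the Poincar\'e sphere}\label{sec:poincare}

\subsection{The map $p$}

The Poincar\'e sphere $\Si$ is $(-1)$ surgery on the left-handed trefoil. Let $T$ be
$0$ surgery on that knot, with $w$ generating $H_1(T)$, and put
$\tf(Z):=\cf(Z\#T)$. By (F2) there is an exact sequence
\begin{equation}\label{eqn:p}
\cdots\to\tf(Z)\overset\eps\to\cf(Z)\overset p\to\cf(Z\#\Si)\overset\pi\to\tf(Z)
\to\cdots.
\end{equation}
Its maps commute, up to scalars, with those given by surgery in $Z$. We write $p^k$
for the composite $\cf(Z)\to\cf(Z\#k\Si)$.

Since $T$ is a torus bundle, $Y\#T$ is a genus one closure of the complement of a
ball in $Y$. So $\tf(Y)$ consists of one or two copies of $\cs(Y)$. To treat both
theories at once, let $|V|$ denote the dimension of a vector space $V$ in the monopole
theory and half its dimension in the instanton theory.

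We grade $\tf(Y)$ like $\cs(Y)$, and we grade the groups $\cf(Y)$ so that $\pi$ is
even. Then $p$ is even and $\eps$ is odd. Taking $Z=S^3$ in \eqref{eqn:p} shows that
this agrees with the convention of the introduction. In particular, $\cf\od(Y)$ is
finite-dimensional in both theories. Define
\[K_k(Y):=\ker(p^k)\cap\cf\od(Y),\qquad\rho_k(Y):=|\pi K_k(Y\#\Si)|.\]
One may think of $p$ as multiplication by $U$, and of $\rho_k$ as the number of odd
cyclic summands of length at most $k$. Exactness of \eqref{eqn:p} gives
\begin{equation}\label{eqn:rho}
\rho_k(Y)=|K_k(Y\#\Si)|-|K_{k+1}(Y)|+|K_1(Y)|.
\end{equation}

\subsection{Surgery along a selective surface}

Let $F\subset Y$ be a selective surface of genus one, bounded by a knot $D$. Let $Z$
and $Y'$ be $0$ surgery and $(-1)$ surgery on $D$, and put $V:=\cf(Z)$. There is an
exact sequence
\begin{equation}\label{eqn:D}
\cdots\to V\overset a\to\cf(Y)\overset f\to\cf(Y')\overset c\to V\to\cdots,
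\end{equation}
and a similar one for $\tf$ with maps $\tilde a,\tilde f,\tilde c$. We grade $V$ so
that $a$ is even. Then $f$ is even and $c$ is odd.

By (F4), and because $\dim\cs(\Si)=1$, the surface $F$ remains selective in $Y\#\Si$,
and the graded dimension of $V$ is unchanged. So what we prove about $Y$ below applies
also to $Y\#k\Si$.

\begin{lemma}\label{lemma:section}
The map $\eps:\tf(Z)\to V$ has a homogeneous right inverse $j$ such that
$\tilde aj$ is, up to an isomorphism of its domain, the band map $b_F$ for a closure
of genus one. In particular, $\im(\tilde aj)=\tf\ev(Y)$.
\end{lemma}

\begin{proof}
The capped Seifert surfaces of $D$ and of the trefoil are tori. Their connected sum
is a surface of genus two in $Z\#T$. On it, choose disjoint curves $J_1,J_2$, each
formed from the core of a band of $F$ and the core of one of the two Hopf bands of
the trefoil. Attach $2$--handles along $J_1,J_2$ with the surface framing. The surface
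compresses to a sphere, along which we attach a $3$--handle. Turning this cobordism
around gives a map $j_0$ with values in $\tf(Z)$.

The sphere meets the dual knot of $D$ once. So in the cobordism defining
$\tilde aj_0$, turned around, the $3$--handle cancels the $2$--handle on $D$. What
remains are the handles $J_1,J_2$ attached to $Y\#T$. This is the cobordism defining
$b_F$.

In the same way, in the cobordism defining $\eps j_0$ the $3$--handle cancels the
handle on the trefoil. What remains are the handles of the two left-handed Hopf bands,
attached along curves in parallel copies of the torus in $Z$. These are Lefschetz
handles, so $\eps j_0$ is an isomorphism. Take $j:=j_0(\eps j_0)^{-1}$.
\end{proof}

\begin{prop}\label{prop:recursion}
With the above notation,
\begin{description}
\item[(i)] $\rho_1(Y)=|V|+\frac12\bigl(|\tf(Y)|-|\tf(Y')|\bigr)-|\tf\ev(Y)|$;
\item[(ii)] $\rho_{k+1}(Y)=\rho_k(Y')+\rho_1(Y)-|V\ev|$ for $k\ge1$.
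\end{description}
\end{prop}

\begin{proof}
Up to a scalar, $a=a\eps j=\eps\tilde aj$. Therefore
\begin{equation}\label{eqn:kerf}
\ker f=\im a=\eps\bigl(\tf\ev(Y)\bigr)=K_1(Y).
\end{equation}

(i) By Lemma~\ref{lemma:section}, for $Y$ and for $Y\#\Si$, we have
$\tf(Z)=j(V)\oplus\pi\cf(Z\#\Si)$ and $|\tf(Z)|=2|V|$. Applying $\tilde a$ and using
\eqref{eqn:kerf} for $Y\#\Si$, we get
\[\im\tilde a=\tf\ev(Y)\oplus\pi K_1(Y\#\Si).\]
On the other hand, exactness gives $2|\im\tilde a|=|\tf(Z)|+|\tf(Y)|-|\tf(Y')|$.

(ii) The map $\tilde aj$ is odd and has even image, so it vanishes on $V\ev$. Hence for
$v\in V\ev$ we can write $jv=\tilde cy$. Then $\eps y\in K_1(Y')$, and $c\eps y$ equals
$v$ up to a non-zero scalar. Thus
\[\cf\od(Y')=f\bigl(\cf\od(Y)\bigr)\oplus E,\]
where $E\cong V\ev$ and $pE=0$. By \eqref{eqn:kerf} for $Y\#k\Si$, an odd element $x$
satisfies $p^kfx=0$ if and only if $p^{k+1}x=0$. Consequently,
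\[|K_k(Y')|=|K_{k+1}(Y)|-|K_1(Y)|+|V\ev|\qquad(k\ge1).\]
Substitute this, for $Y$ and for $Y\#\Si$, into formula \eqref{eqn:rho} for
$\rho_k(Y')$.
\end{proof}

\begin{cor}\label{cor:rho}
For all $Y$ and $k$, the number $\rho_k(Y)$ is the same in the two theories.
\end{cor}

\begin{proof}
Since $H_2(Y_F)=0$, Proposition~\ref{prop:dim} and Lemma~\ref{lemma:section} show
that $|V|$ and $|V\ev|$ are the same in both theories. So are the graded sizes of
$\tf(Y)$ and $\tf(Y')$. Now use Proposition~\ref{prop:recursion} and induction on $k$,
for all homology spheres simultaneously.
\end{proof}

\subsection{Nilpotency}

\begin{lemma}\label{lemma:nilp}
For every $Y$ there is an $n$ such that $p^n=0$ on $\cf\od(Y\#N\Si)$ for all $N\ge0$.
\end{lemma}

\begin{proof}
For monopoles, $\cf\od$ is contained in the reduced group. By the isomorphism with
Heegaard Floer homology \cite{KLT} and the K\"unneth formula \cite{OS2}, adding $\Si$
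does not change the reduced group or its position relative to the top of the free
summand. That top rises by $2$ \cite{Fr3}. The map $p$ does not raise degrees, and
the claim follows.

For instantons, first let $Z$ be $0$ surgery on any knot in a homology sphere, and put
$Z_N:=Z\#N\Si$. The operator $\theta:=u^2-64$ commutes with the maps in \eqref{eqn:p}.
It is nilpotent on $\cf(Z_N)$ and zero on $\tf(Z_N)$ \cite{Fr1}. Scaduto \cite{Sc} shows
that
\[\dim\tf(Z_N)=2\dim\ker\bigl(\theta|\cf(Z_N)\bigr).\]
By (F4) this number, say $2b$, is independent of $N$. The kernel and cokernel of
$p:\cf(Z_N)\to\cf(Z_{N+1})$ are killed by $\theta$, so each has dimension at most $b$.
Their dimensions add up to $2b$. Hence $\im p=\theta\,\cf(Z_{N+1})$, and $\dim\cf(Z_N)$
is independent of $N$. It follows that $p^n=0$ on every $\cf(Z_N)$ when
$n\ge\dim\cf(Z)$.

By the exact triangle, the assertion of the lemma is therefore preserved under
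$(\pm1)$ surgery on a knot. It holds for $S^3$, since \eqref{eqn:p} and induction give
$\cf\od(N\Si)=0$. Every homology sphere arises from $S^3$ by a sequence of such
surgeries.
\end{proof}

\begin{prop}\label{prop:odd}
For $N\gg0$, the number $|\cf\od(Y\#N\Si)|$ is the same in the two theories.
\end{prop}

\begin{proof}
Choose $n$ as in Lemma~\ref{lemma:nilp} for both theories, and let $N\ge n$. Filter
$\cf\od(Y\#N\Si)$ by the images of the maps $p^i$. The $i$th quotient is
\[\cf\od(Y\#(N-i)\Si)\big/(\ker p^i+\im p).\]
Its size is $(\rho_n-\rho_i)(Y\#(N-i-1)\Si)$, where $\rho_0=0$. Sum over $0\le i<n$ and
apply Corollary~\ref{cor:rho}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We return to rational coefficients. The equivariant instanton homology of $Y$ is the
homology of a finite free complex over $\q[u]$. It has rank one, and its torsion
submodule is $\hat I(Y)$. By Fukaya's theorem, connected sum corresponds to tensor
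product of these complexes. See \cite{Fu}, \cite[Sections~7.3--7.4]{Do} and \cite{ME}.
The same statements hold for $HF^-$ and $\hfr$ over $\q[U]$ \cite{OS2}. In particular,
adding $\Si$ changes neither reduced group as a $\z/2$--graded vector space.

\subsection{Proof of Theorem~\ref{thm:red}}

(i) If $h(Y)\ge0$ then $I(Y)$ and $\hat I(Y)$ differ only in even degrees \cite{Fr1}.
So for $N\gg0$ the instanton group $\cf\od(Y\#N\Si)$ has the dimension of
$\hat I\od(Y)$. By \cite{KLT}, the monopole group has the dimension of $\hfr\od(Y)$.
Proposition~\ref{prop:odd} gives
\[\dim\hat I\od(Y)=2\dim\hfr\od(Y).\]
In both theories, the even part of the reduced group of $Y$ is dual to the odd part for
$-Y$. This proves (i).

(ii) The $\z/8$--grading makes the generalized eigenspaces of $u$ for $8$ and $-8$
isomorphic as modules over $\q[u^2-64]$. Let $r'_k(Y)$ be the number of cyclic summands
of length greater than $k$ in the first of these. Let $r_k(Y)$ be the corresponding
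number for $\hfr(Y)$. By (i),
\[\ell(Y):=\sum_{k\ge0}r_k(Y)=\sum_{k\ge0}r'_k(Y).\]
The K\"unneth formula gives
$\ell(Y\#Y')=\ell(Y)+\ell(Y')+2\sum_kr_k(Y)r_k(Y')$, and likewise with $r'$. Hence
\begin{equation}\label{eqn:gram}
\sum_kr_k(Y)r_k(Y')=\sum_kr'_k(Y)r'_k(Y').
\end{equation}

Suppose that $r_k=r'_k$ for all homology spheres and all $k<m$. Choose $Y'$ such that
the longest summand of $\hfr(Y')$ has length $m+1$. For example, take $(-1)$ surgery on
the right-handed $(2,4m+3)$ torus knot \cite{OS1}. Then
\[\sum_{k\ge m}r'_k(Y')=r_m(Y'),\qquad\sum_{k\ge m}r'_k(Y')^2=r_m(Y')^2.\]
As $r'_k$ is non-negative and non-increasing in $k$, this forces $r'_k(Y')=r_k(Y')$ for
all $k$. Now \eqref{eqn:gram} gives $r_m(Y)=r'_m(Y)$ for every $Y$. Induction on $m$
proves (ii).\qed

\subsection{Proof of Theorem~\ref{thm:hd}}

Let $\lambda$ be the Casson invariant, normalized by $\lambda(\Si)=-1$. With our grading
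conventions, Taubes' theorem \cite{Ta} and the definition of $h$ in \cite{Fr1} give
\[-\lambda(Y)=\tfrac12\chi(I(Y))=\tfrac12\chi(\hat I(Y))+h(Y).\]
The corresponding formula of Ozsv\'ath and Szab\'o \cite[Theorem~1.3]{OS1} reads
\[-\lambda(Y)=\chi(\hfr(Y))+\tfrac12d(Y).\]
(They grade the reduced group as a quotient of $HF^+$, which reverses its parity.) By
Theorem~\ref{thm:red}\,(i) we have $\chi(\hat I(Y))=2\chi(\hfr(Y))$, and the theorem
follows.\qed

\begin{thebibliography}{99}

\bibitem{BLY} J.~A. Baldwin, Z.~Li, and F.~Ye. Sutured instanton homology and Heegaard
diagrams. arXiv:2011.09424.

\bibitem{BS1} J.~A. Baldwin and S.~Sivek. A contact invariant in sutured monopole
homology. \emph{Forum Math. Sigma} 4, 2016.

\bibitem{BS2} J.~A. Baldwin and S.~Sivek. Instanton Floer homology and contact
structures. \emph{Selecta Math.} 22, 2016.

\bibitem{BS3} J.~A. Baldwin and S.~Sivek. Khovanov homology detects the trefoils.
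\emph{Duke Math. J.} 171, 2022.

\bibitem{Bl} J.~M. Bloom. A link surgery spectral sequence in monopole Floer homology.
\emph{Adv. Math.} 226, 2011.

\bibitem{DLM} A.~Daemi, X.~Liu, and M.~Miller Eismeier. Instantons, indefinite
4-manifolds, and Dehn surgery. arXiv:2608.27904.

\bibitem{Do} S.~K. Donaldson. \emph{Floer homology groups in Yang-Mills theory}.
Cambridge University Press, 2002.

\bibitem{Fre} J.~Freeman. \emph{The surgery exact triangle in monopole Floer homology
with $\z[i]$ coefficients}. PhD thesis, MIT, 2021.

\bibitem{Fr1} K.~A. Fr\o yshov. Equivariant aspects of Yang-Mills Floer theory.
\emph{Topology} 41:525--552, 2002.

\bibitem{Fr2} K.~A. Fr\o yshov. An inequality for the $h$-invariant in instanton Floer
theory. \emph{Topology} 43:407--432, 2004.

\bibitem{Fr3} K.~A. Fr\o yshov. Monopole Floer homology for rational homology
3-spheres. \emph{Duke Math. J.} 155:519--576, 2010.

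\bibitem{Fr4} K.~A. Fr\o yshov. Mod 2 instanton homology and 4-manifolds with boundary.
arXiv:2307.03950.

\bibitem{Fu} K.~Fukaya. Floer homology of connected sum of homology 3-spheres.
\emph{Topology} 35, 1996.

\bibitem{GLW} S.~Ghosh, Z.~Li, and C.-M.~M. Wong. On the tau invariants in instanton
and monopole Floer theories. arXiv:1910.01758.

\bibitem{He} M.~Hedden. Knot Floer homology of Whitehead doubles. \emph{Geom. Topol.}
11, 2007.

\bibitem{KM1} P.~B. Kronheimer and T.~S. Mrowka. \emph{Monopoles and three-manifolds}.
Cambridge University Press, 2007.

\bibitem{KM2} P.~B. Kronheimer and T.~S. Mrowka. Knots, sutures, and excision.
\emph{J. Differential Geom.} 84, 2010.

\bibitem{KMOS} P.~B. Kronheimer, T.~S. Mrowka, P.~Ozsv\'ath, and Z.~Szab\'o. Monopoles
and lens space surgeries. \emph{Ann. of Math.} 165, 2007.

\bibitem{KLT} \c C.~Kutluhan, Y.-J. Lee, and C.~H. Taubes. HF=HM, I--V.
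\emph{Geom. Topol.} 24, 2020.

\bibitem{Li} Z.~Li. Knot homologies in monopole and instanton theories via sutures.
\emph{J. Symplectic Geom.} 19, 2021.

\bibitem{LY1} Z.~Li and F.~Ye. Instanton Floer homology, sutures, and Heegaard
diagrams. arXiv:2010.07836.

\bibitem{LY2} Z.~Li and F.~Ye. Instanton Floer homology, sutures, and Euler
characteristics. arXiv:2101.05169.

\bibitem{LY3} Z.~Li and F.~Ye. Knot surgery formulae for instanton Floer homology I:
the main theorem. arXiv:2206.10077.

\bibitem{LRS} J.~Lin, D.~Ruberman, and N.~Saveliev. On the monopole Lefschetz number of
finite-order diffeomorphisms. \emph{Geom. Topol.} 25, 2021; and On the Fr\o yshov
invariant and monopole Lefschetz number. \emph{J. Differential Geom.} 123, 2023.

\bibitem{ME} M.~Miller Eismeier. Equivariant instanton homology. arXiv:1907.01091.

\bibitem{OS1} P.~Ozsv\'ath and Z.~Szab\'o. Absolutely graded Floer homologies and
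intersection forms for four-manifolds with boundary. \emph{Adv. Math.} 173, 2003.

\bibitem{OS2} P.~Ozsv\'ath and Z.~Szab\'o. Holomorphic disks and three-manifold
invariants: properties and applications. \emph{Ann. of Math.} 159, 2004.

\bibitem{QY} H.~Qiu and F.~Ye. Monopole triangle over integers. arXiv:2606.29882.

\bibitem{Sc} C.~W. Scaduto. Instantons and odd Khovanov homology. \emph{J. Topol.} 8,
2015.

\bibitem{TY} L.~Tang and F.~Ye. Eigendecomposition for instantons via
infinity-category. arXiv:2611.30364.

\bibitem{Ta} C.~H. Taubes. Casson's invariant and gauge theory.
\emph{J. Differential Geom.} 31, 1990.

\end{thebibliography}

\end{document}
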